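# Unconditional bases in nonseparable $L_p$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Enflo and Rosenthal proved in 1973 that, for $1<p<\infty$, $p\neq2$ and a finite measure $\mu$, the space $L_p(\mu)$ does not embed into a space with an unconditional basis if its density is at least $\aleph_\omega$. They left open what happens at smaller uncountable densities. We prove in ZFC that every $L_p(\mu)$ of density $\aleph_1$, $1<p<\infty$, has an unconditional basis. Under Jensen's square principles, in particular if $V=L$, the same holds at every density $\aleph_n$. Hence the bound $\aleph_\omega$ cannot be lowered in ZFC.

## 1. Introduction

A family $(h_i)_{i\in I}$ of nonzero vectors in a Banach space is an *unconditional basis* if its span is dense and there is a constant $K$ such that
$$\Big\|\sum \varepsilon_i a_ih_i\Big\|\le K\Big\|\sum a_ih_i\Big\|$$
for all finitely supported scalars $(a_i)$ and all signs $(\varepsilon_i)$.

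### Previous results

Let $1<p<\infty$, $p\ne 2$, and let $\mu$ be finite. If $L_p(\mu)$ is separable, it has an unconditional basis, by the Paley–Marcinkiewicz theorem on the Haar system. In the other direction there is the following result.

**Theorem (Enflo–Rosenthal [2]).** *If $\operatorname{dens}L_p(\mu)\ge\aleph_\omega$, then $L_p(\mu)$ is not isomorphic to a subspace of a Banach space with an unconditional basis.*

The Enflo–Rosenthal problem asks whether such an embedding can exist when $\aleph_1\le \operatorname{dens}L_p(\mu)<\aleph_\omega$; see [9, Problem 1.1]. Johnson and Schechtman [5, Introduction] report trying unsuccessfully to decide whether there is an unconditional basis at density $\aleph_1$. I know of no earlier answer, even a consistent one, at any density in this range.

### New results

**Theorem A (ZFC).** *For $1<p<\infty$, every space $L_p(\mu)$ of density $\aleph_1$ has an unconditional basis.*

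This answers the problem affirmatively, with a basis of the space itself. It is the case $n=1$ of the next theorem, whose hypothesis is empty for $n\le1$.

**Theorem B.** *Let $n<\omega$ and assume $\square_{\omega_k}$ for $1\le k<n$. There is an orthogonal family $\mathcal H$ of $\{0,1,-1\}$-valued functions on $\{-1,1\}^{\omega_n}$, each depending on finitely many coordinates, which is an unconditional basis of $L_p(\{-1,1\}^{\omega_n})$ for every $1<p<\infty$. Its constant is bounded in terms of $n$ and $p$.*

*Consequently, for $1<p<\infty$, every $L_p(\mu)$ of density at most $\aleph_n$ has an unconditional basis.*

The square principles hold in the constructible universe $L$ [4]. Combining Theorem B with the Enflo–Rosenthal theorem gives a complete classification there.

**Corollary C.** *Assume $\square_{\omega_k}$ for all $1\le k<\omega$. For finite $\mu$ and $1<p<\infty$, $p\ne2$, the following are equivalent:*

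1. *$L_p(\mu)$ has an unconditional basis;*
2. *$L_p(\mu)$ embeds into a space with an unconditional basis;*
3. *$\operatorname{dens}L_p(\mu)<\aleph_\omega$.*

In particular, if ZFC is consistent, it does not prove the Enflo–Rosenthal conclusion at any density below $\aleph_\omega$. I do not know whether the square hypothesis can be removed for $n\ge2$; see Section 7.

### The method

The organizing idea has a parallel in Hanson's extension of Ressayre's uniqueness theorem to continuous logic [3]. There a transfinite construction is studied through its small closed subsets. The key point [3, Proposition 1.7] is that a closed set can be moved to the front of the construction, and what remains is still a construction over that set, *with the same defining data*.

In our probabilistic setting, martingale differences take the place of atomic extensions. Each Walsh function receives $n+1$ labels. After the coordinates in a closed set $G$ are frozen, the remaining Walsh functions form $n+1$ or fewer martingales whose differences are indexed by *the same labels* (Lemma 4). The labels do not depend on $G$, so finitely many square functions control the conditional expectations onto all closed sets at once (Proposition 6). This produces Muckenhoupt weights, and a bootstrap from $p=2$ gives unconditionality. No model theory is needed in the proofs.

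### Notation

Scalars are real; the complex case follows by complexification. The cube $\{-1,1\}^\Gamma$ carries the uniform product measure, and $r_x$ ($x\in\Gamma$) are its coordinate functions. For finite $S\subseteq\Gamma$ let $\chi_S=\prod_{x\in S}r_x$. A *polynomial* is a finite sum $f=\sum_S\hat f(S)\chi_S$. Polynomials are dense in $L_p$ for $p<\infty$.

For $G\subseteq \Gamma$, let $E_G$ be the conditional expectation given $(r_x)_{x\in G}$. Thus $E_G\chi_S=\chi_S$ if $S\subseteq G$, and $E_G\chi_S=0$ otherwise. We write $p'=p/(p-1)$.

## 2. Coherent maps

Let $\kappa$ be an infinite cardinal. The principle $\square_\kappa$ asserts that there are closed unbounded sets $C_\gamma\subseteq\gamma$, for limit $\gamma<\kappa^+$, of order type at most $\kappa$, such that $C_\lambda=C_\gamma\cap\lambda$ whenever $\lambda<\gamma$ is a limit point of $C_\gamma$. The principle $\square_\omega$ holds in ZFC: take cofinal sets of order type $\omega$.

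A *coherent map on $\kappa^+$* assigns to all $\beta\le\alpha<\kappa^+$ a finite set $\rho(\beta,\alpha)\subseteq\kappa$ so that:

* **(ρ1)** $0\in\rho(\beta,\alpha)$;
* **(ρ2)** $\rho(\beta,\alpha)\,\triangle\,\rho(\beta,\gamma)\subseteq\rho(\alpha,\gamma)$ whenever $\beta\le\alpha\le\gamma$;
* **(ρ3)** $\{\beta\le\alpha:\rho(\beta,\alpha)\subseteq H\}$ is finite for every $\alpha$ and every finite $H\subseteq\kappa$.

This is a set-valued variant of Todorcevic's $\rho$-function [12], and the construction below follows his method. Notaro [7] makes a related use of squares to build large lattices with finite principal ideals.

**Lemma 1.** *If $\square_\kappa$ holds, there is a coherent map on $\kappa^+$.*

*Proof.* We define $\rho(\cdot,\gamma)$ by recursion on $\gamma$, checking the conditions as we go. Always put $\rho(\gamma,\gamma)=\{0\}$. Condition (ρ2) is trivial when $\alpha=\gamma$.

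If $\gamma=\delta+1$, put $\rho(\beta,\gamma)=\rho(\beta,\delta)$ for $\beta\le\delta$. All three conditions persist.

Let $\gamma$ be a limit, and let $(c_i)_{i<\theta}$, $\theta\le\kappa$, enumerate $C_\gamma$ increasingly. Define finite subsets of $\kappa$ by
$$K_i=\{i\}\quad(i=0\text{ or }i\text{ a limit}),\qquad K_{i+1}=K_i\cup\rho(c_i,c_{i+1})\cup\{i+1\}.$$
For $\beta<\gamma$ let $i(\beta)$ be the least $i$ with $\beta\le c_i$, and put
$$\rho(\beta,\gamma)=\rho(\beta,c_{i(\beta)})\cup K_{i(\beta)}.$$
Condition (ρ1) is clear. If $\rho(\beta,\gamma)\subseteq H$, then $i(\beta)\in H$ and $\rho(\beta,c_{i(\beta)})\subseteq H$. This gives (ρ3).

We claim that
$$\rho(\beta,\gamma)\,\triangle\,\rho(\beta,c_i)\subseteq K_i\qquad(\beta\le c_i).\tag{1}$$
We use induction on $i$. The claim is clear if $i(\beta)=i$, so suppose $i(\beta)<i$. If $i$ is a limit, then $C_{c_i}=\{c_j:j<i\}$. So $\rho(\beta,c_i)$ and $\rho(\beta,\gamma)$ are given by the same formula and are equal. If $i=j+1$, then $\beta\le c_j$. By (1) for $j$ and (ρ2) below $\gamma$, the symmetric difference is contained in $K_j\cup\rho(c_j,c_i)\subseteq K_i$.

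Finally, let $\beta\le\alpha<\gamma$ and $i=i(\alpha)$. By (ρ2) below $\gamma$ and (1),
$$\rho(\beta,\alpha)\,\triangle\,\rho(\beta,\gamma)\subseteq\rho(\alpha,c_i)\cup K_i=\rho(\alpha,\gamma).\qquad\blacksquare$$

## 3. Labels, closed sets and the basis

Fix $n$ as in Theorem B and put $\Gamma=\omega_n$. By Lemma 1, for each $j<n$ we can fix a coherent map $\rho_j$ on $\omega_{n-j}$. Its values are finite subsets of $\omega_{n-j-1}$.

Define linearly ordered sets
$$X_0=\Gamma,\qquad X_{j+1}=\omega_{n-j-1}\times X_j\quad(j<n).$$
The products are ordered lexicographically, with the first coordinate compared first. For $z\in X_j$, call the first coordinate $\bar z\in\omega_{n-j}$ its *head* and the last coordinate $\pi(z)\in\Gamma$ its *base point*. For $j=0$ both equal $z$. Note that $z\le t$ implies $\bar z\le\bar t$.

For $j<n$ and $z\le t$ in $X_j$, put
$$R_t(z)=\rho_j(\bar z,\bar t)\times\{z\}\subseteq X_{j+1}.$$
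This set is finite and nonempty, and its elements have the same base point as $z$. If all elements of $Z$ are at most $t$, write $R_t[Z]=\bigcup_{z\in Z}R_t(z)$.

**Labels.** For a nonempty finite $S\subseteq\Gamma$, define nonempty finite sets $S_j\subseteq X_j$ and labels $\ell_j(S)\in X_j$, for $0\le j\le n$, by
$$S_0=S,\qquad \ell_j(S)=\max S_j,\qquad S_{j+1}=R_{\ell_j(S)}[S_j].$$
Write $\ell(S)=(\ell_0(S),\dots,\ell_n(S))$, and let $\mathcal T$ be the set of all tuples arising in this way.

**Closed sets.** Let $0\le k\le n$, let $t_j\in X_j$ for $j<k$, and let $D$ be an initial segment of $X_k$, possibly empty. Define, downwards,
$$G_k=D,\qquad G_j=\{z\in X_j: z\le t_j,\ R_{t_j}(z)\subseteq G_{j+1}\}\quad(j<k).\tag{2}$$
A set $G=G_0\subseteq\Gamma$ obtained in this way is *closed*. The empty set is closed. When $D=\{z:z\le t_k\}$ we write $G=G(t_0,\dots,t_k)$. This set increases with $t_k$.

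**Lemma 2.** *If $\ell_j(S)=t_j$ for all $j<k$, then $S\subseteq G(t_0,\dots,t_k)$ if and only if $\ell_k(S)\le t_k$.*

*Proof.* For $j<k$, all elements of $S_j$ are at most $t_j$, and $S_{j+1}=R_{t_j}[S_j]$. Hence $S_j\subseteq G_j$ if and only if $S_{j+1}\subseteq G_{j+1}$. Finally, $S_k\subseteq G_k$ if and only if $\ell_k(S)\le t_k$. $\blacksquare$

For $t\in\mathcal T$ put $B(t)=\{\pi(t_0),\dots,\pi(t_n)\}$.

**Lemma 3.** *For $t\in\mathcal T$, the set $G(t)$ is finite, and*
$$\ell(S)=t\iff B(t)\subseteq S\subseteq G(t).$$

*Proof.* Let $G_j$ be the sets in (2) for $G(t)$. The heads of elements of $G_n$ are natural numbers at most $\bar t_n$. Suppose the heads of elements of $G_{j+1}$ form a finite set $H$. The head $\beta$ of any element of $G_j$ satisfies $\beta\le\bar t_j$ and $\rho_j(\beta,\bar t_j)\subseteq H$. By (ρ3) there are finitely many such $\beta$. By downward induction, $G_0$ is finite.

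If $\ell(S)=t$, then $S\subseteq G(t)$ by Lemma 2. Also $B(t)\subseteq S$, since $\pi[S_j]=S$ for every $j$.

For the converse, given $x\in G(t)$, define $T_0(x)=\{x\}$ and $T_{j+1}(x)=R_{t_j}[T_j(x)]$. Then $T_j(x)\subseteq G_j$, and its elements have base point $x$. If $S\subseteq G(t)$ and $\ell_i(S)=t_i$ for all $i<j$, then
$$S_j=\bigcup_{x\in S}T_j(x).$$
Applying this to some set with label $t$ shows that $t_j\in T_j(\pi(t_j))$ for every $j$.

Now let $B(t)\subseteq S\subseteq G(t)$. If $\ell_i(S)=t_i$ for all $i<j$, the same formula gives $t_j\in S_j\subseteq G_j$. All elements of $G_j$ are at most $t_j$, so $\ell_j(S)=t_j$. By induction, $\ell(S)=t$. $\blacksquare$

**The basis.** Let $\mathcal H$ consist of the constant $1$ and the functions
$$h_{t,\eta}=\chi_{B(t)}\prod_{x\in G(t)\setminus B(t)}\frac{1+\eta_xr_x}{2},\qquad t\in\mathcal T,\quad\eta\in\{-1,1\}^{G(t)\setminus B(t)}.$$
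For fixed $t$, these functions have disjoint supports. By Lemma 3 they span the same space as $\{\chi_S:\ell(S)=t\}$. Hence $\mathcal H$ is orthogonal and spans the polynomials. For $n=0$ it is the Haar system.

## 4. Moving a closed set to the front

Fix a closed set $G$, together with data $k,t_j,G_j$ as in (2). For $0\le j\le k+1$, call a nonempty finite set $S$ *$j$-good* if $\ell_i(S)\in G_i$ for all $i<j$. We declare the empty set to be $j$-good for every $j$.

**Lemma 4.**

**(a)** *A finite set $S$ is contained in $G$ if and only if it is $(k+1)$-good.*

**(b)** *For each $j\le k$ there are a linear order $\prec_j$ on $\Gamma\setminus G$ and an injective partial map $m_j$ from $\Gamma\setminus G$ to $X_j$ with the following property. If $S$ is $j$-good but not $(j+1)$-good, then $\ell_j(S)=m_j(x)$, where $x$ is the $\prec_j$-largest element of $S\setminus G$.*

*Proof.* **Step 1.** For $1\le j\le k$,
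$$(\xi,s)\in G_j\ \text{ and }\ z\le s\text{ in }X_{j-1}\quad\Longrightarrow\quad(\xi,z)\in G_j.\tag{3}$$
For $j=k$ this holds because $G_k$ is an initial segment. Let $j<k$ and assume (3) for $j+1$. We have $(\xi,z)\le(\xi,s)\le t_j$. An element of $R_{t_j}((\xi,z))$ has the form $(\zeta,(\xi,z))$ with $\zeta\in\rho_j(\xi,\bar t_j)$. Since $(\xi,s)\in G_j$, we have $(\zeta,(\xi,s))\in G_{j+1}$. By the induction hypothesis, $(\zeta,(\xi,z))\in G_{j+1}$. Thus $(\xi,z)\in G_j$.

**Step 2.** For $j<k$,
$$s\in G_j\ \text{ and }\ z\le s\quad\Longrightarrow\quad R_s(z)\setminus G_{j+1}=R_{t_j}(z)\setminus G_{j+1}.\tag{4}$$
Indeed, $\bar z\le\bar s\le\bar t_j$. By (ρ2), every element of $R_s(z)\,\triangle\,R_{t_j}(z)$ has the form $(\xi,z)$ with $\xi\in\rho_j(\bar s,\bar t_j)$. Then $(\xi,s)\in R_{t_j}(s)\subseteq G_{j+1}$, so $(\xi,z)\in G_{j+1}$ by (3).

**Step 3.** For $j<k$ and $Z\subseteq X_j$, put
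$$\Phi_j(Z)=R_{t_j}[\{z\in Z:z\le t_j\}]\setminus G_{j+1}.$$
This operation preserves unions, and $\Phi_j(G_j)=\varnothing$. If $\ell_j(S)\in G_j$, then (4) gives
$$S_{j+1}\setminus G_{j+1}=\Phi_j(S_j)=\Phi_j(S_j\setminus G_j).\tag{5}$$
For $x\in\Gamma\setminus G$, define $U_0(x)=\{x\}$ and $U_{j+1}(x)=\Phi_j(U_j(x))$. These finite sets do not depend on $S$, and their elements have base point $x$. By (5) and induction, every nonempty $j$-good set $S$, with $j\le k$, satisfies
$$S_j\setminus G_j=\bigcup_{x\in S\setminus G}U_j(x).\tag{6}$$

**Proof of (a).** We may assume $S\ne\varnothing$. If $S\subseteq G$ is $j$-good and $j\le k$, then $S_j\subseteq G_j$ by (6), so $S$ is $(j+1)$-good. Every set is $0$-good, so $S$ is $(k+1)$-good.

Conversely, let $S$ be $(k+1)$-good. Then $S_k\subseteq G_k$, because $G_k$ is an initial segment. Suppose $j<k$ and $S_{j+1}\subseteq G_{j+1}$. Then $\Phi_j(S_j)=\varnothing$ by (5). Also $\max S_j\le t_j$, since $\ell_j(S)\in G_j$. Hence $S_j\subseteq G_j$. By downward induction, $S\subseteq G$.

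**Proof of (b).** Put $m_j(x)=\max U_j(x)$ whenever $U_j(x)\neq\varnothing$. This map is injective because $\pi(m_j(x))=x$. Order $\Gamma\setminus G$ by placing the points outside the domain of $m_j$ first, in any order, and ordering the others by their values under $m_j$.

If $S$ is $j$-good but not $(j+1)$-good, then $\ell_j(S)=\max S_j\notin G_j$. So $\ell_j(S)=\max(S_j\setminus G_j)$, and (6) gives the conclusion. $\blacksquare$

## 5. One majorant for all closed sets

From now on put $\ell_j(\varnothing)=*$ for every $j$, where $*$ is a new symbol. For $J\subseteq\{0,\dots,n\}$ let $\ell_J(S)=(\ell_j(S))_{j\in J}$. Take orthonormal vectors $e_u$ indexed by the values $u$ of $\ell_J$. For a polynomial $f$ define
$$V_Jf=\sum_S\hat f(S)\chi_S\,e_{\ell_J(S)},\qquad Wf=\max_{J\subseteq\{0,\dots,n\}}|V_Jf|,$$
where $|\cdot|$ is the Hilbert norm, taken pointwise. The operator $W$ is pointwise sublinear, and $Wf\ge|V_\varnothing f|=|f|$. If $f$ depends only on the coordinates in a finite set $A$, so does $Wf$.

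We need a standard exponential inequality (compare [1, 8]), and include its proof.

**Lemma 5.** *Let $r_1,\dots,r_m$ be independent uniform signs, and let $u_i$ be a Hilbert-space-valued function of $r_1,\dots,r_{i-1}$. For $a,\lambda>0$,*
$$\mathbb P\Big(\Big|\sum_i r_iu_i\Big|>\lambda a,\ \ \sum_i|u_i|^2\le a^2\Big)\le2e^{-\lambda^2/2}.$$

*Proof.* The function $s\mapsto\cosh\sqrt s$ is convex on $[0,\infty)$. We have $|y\pm u|^2=|y|^2+|u|^2\pm2\langle y,u\rangle$ and $|\langle y,u\rangle|\le|y||u|$. Therefore
$$\frac{\cosh|y+u|+\cosh|y-u|}2\le\frac{\cosh(|y|+|u|)+\cosh(|y|-|u|)}2=\cosh|y|\cosh|u|.$$
Since $\cosh|u|\le e^{|u|^2/2}$, the sequence
$$Z_i=\cosh\Big(\theta\Big|\sum_{l\le i}r_lu_l\Big|\Big)\exp\Big(-\frac{\theta^2}2\sum_{l\le i}|u_l|^2\Big)$$
is a supermartingale with $Z_0=1$. Take $\theta=\lambda/a$. On the event in question $Z_m\ge\frac12e^{\lambda^2/2}$, and Markov's inequality applies. $\blacksquare$

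**Proposition 6.** *There is a constant $C_n$ such that, for every strictly positive polynomial $f$ and every closed set $G$,*
$$(E_Gf)\cdot E_G\Big(\frac1{Wf}\Big)\le C_n\quad\text{everywhere}.$$

*Proof.* Fix data for $G$ as in Section 4. Fix the values of the coordinates in $G$, and let $\mathbb P_G$ denote probability in the remaining coordinates. Only finitely many coordinates are involved. On this fibre $E_Gf$ is a constant $c>0$.

For $0\le j\le k+1$ and $J\subseteq\{j,\dots,n\}$, put
$$V_J^j=\sum_{S\ j\text{-good}}\hat f(S)\chi_S\,e_{\ell_J(S)},\qquad Y_j=\max_{J\subseteq\{j,\dots,n\}}|V_J^j|.$$
Then $Y_0=Wf$. By Lemma 4(a), $Y_{k+1}\ge|V_\varnothing^{k+1}|=c$.

Let $j\le k$ and $J\subseteq\{j+1,\dots,n\}$. Then
$$V_J^j-V_J^{j+1}=\sum_{\xi\in X_j\setminus G_j}d_\xi,\qquad d_\xi=\sum_{\substack{S\ j\text{-good}\\ \ell_j(S)=\xi}}\hat f(S)\chi_S\,e_{\ell_J(S)}.$$
Grouping the coordinates of $V^j_{J\cup\{j\}}$ according to the value of $\ell_j$ shows that
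$$\sum_{\xi\in X_j\setminus G_j}|d_\xi|^2\le|V^j_{J\cup\{j\}}|^2\le Y_j^2.\tag{7}$$

By Lemma 4(b), if the sum defining $d_\xi$ is nonempty, then $\xi=m_j(x)$ for a unique $x\notin G$. Moreover, $x$ is the $\prec_j$-largest element of $S\setminus G$ for every $S$ in that sum. On our fibre, therefore, $d_\xi=r_xu_x$, where $u_x$ depends only on the coordinates $y\notin G$ with $y\prec_jx$. Different $\xi$ correspond to different $x$.

So Lemma 5 applies to $V_J^j-V_J^{j+1}$, with the coordinates listed in the order $\prec_j$. Using (7) and $|V_J^j|\le Y_j$, and summing over the at most $2^n$ choices of $J$, we get
$$\mathbb P_G\big(Y_j\le a,\ Y_{j+1}>(1+\lambda)a\big)\le2^{n+1}e^{-\lambda^2/2}\qquad(a,\lambda>0).\tag{8}$$

Let $0<a<c(1+\lambda)^{-(n+1)}$. Then $Y_{k+1}>(1+\lambda)^{k+1}a$ on the whole fibre. Hence, at any point where $Y_0\le a$, there is $j\le k$ with
$$Y_j\le(1+\lambda)^ja\quad\text{and}\quad Y_{j+1}>(1+\lambda)^{j+1}a.$$
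Apply (8) for each $j$, and let $a$ increase to $c(1+\lambda)^{-(n+1)}$. This gives
$$\mathbb P_G\Big(\frac c{Wf}>(1+\lambda)^{n+1}\Big)\le(n+1)2^{n+1}e^{-\lambda^2/2}.$$
Integrating this tail estimate proves the proposition, with
$$C_n=1+(n+1)^22^{n+1}\int_0^\infty(1+\lambda)^ne^{-\lambda^2/2}\,d\lambda.\qquad\blacksquare$$

## 6. Unconditionality

We use the following finite form of a theorem of Thiele, Treil and Volberg [11, Theorem 3.1 of the arXiv version].

**Weighted martingale theorem.** *Let $\mathcal F_0\subseteq\dots\subseteq\mathcal F_m$ be a filtration of a finite probability space, with $\mathcal F_0$ trivial. Let $v>0$ satisfy $\mathbb E(v\mid\mathcal F_i)\,\mathbb E(v^{-1}\mid\mathcal F_i)\le Q$ for all $i$. Then all martingale differences $d_1,\dots,d_m$ and all signs $\varepsilon_i$ satisfy*
$$\Big\|\sum\varepsilon_id_i\Big\|_{L_2(v)}\le CQ\,\Big\|\sum d_i\Big\|_{L_2(v)},$$
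*where $C$ is an absolute constant.*

The weight need not be $\mathcal F_m$-measurable, since the full $\sigma$-algebra can be appended to the filtration. Applying the inequality in both directions and averaging over signs gives
$$(CQ)^{-2}\Big\|\sum d_i\Big\|^2_{L_2(v)}\le\sum\|d_i\|^2_{L_2(v)}\le(CQ)^2\Big\|\sum d_i\Big\|_{L_2(v)}^2.\tag{9}$$

For each value $t$ of $\ell$, including $\ell(\varnothing)$, and each choice of signs $\varepsilon=(\varepsilon_t)$, put
$$\Delta_tf=\sum_{\ell(S)=t}\hat f(S)\chi_S,\qquad M_\varepsilon f=\sum_t\varepsilon_t\Delta_tf.$$

**Lemma 7.** *Let $v$ be a strictly positive polynomial with $(E_Gv)E_G(v^{-1})\le Q$ for all closed $G$. Then every polynomial $f$ of mean zero satisfies*
$$\|M_\varepsilon f\|_{L_2(v)}\le(CQ)^{2(n+1)}\|f\|_{L_2(v)}.$$

*Proof.* Work on a finite cube on which $f$ and $v$ are defined. Fix $k\le n$ and $t_0,\dots,t_{k-1}$. Let $g$ be the part of the Walsh expansion of $f$ over the nonempty sets $S$ with $\ell_j(S)=t_j$ for all $j<k$. Let $\xi_1<\dots<\xi_m$ be the values of $\ell_k$ that occur in $g$.

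The closed sets
$$G^0=\varnothing,\qquad G^i=G(t_0,\dots,t_{k-1},\xi_i)\quad(1\le i\le m)$$
increase with $i$. By Lemma 2, $E_{G^i}g-E_{G^{i-1}}g$ is exactly the part of $g$ with $\ell_k(S)=\xi_i$. Thus (9) applies to the splitting of $g$ according to $\ell_k$.

Doing this successively for $k=0,\dots,n$ gives
$$(CQ)^{-2(n+1)}\|f\|_{L_2(v)}^2\le\sum_t\|\Delta_tf\|^2_{L_2(v)}\le(CQ)^{2(n+1)}\|f\|^2_{L_2(v)}.$$
The middle term is unchanged when $f$ is replaced by $M_\varepsilon f$. $\blacksquare$

Call $p\in(1,\infty)$ *admissible* if there is a constant $K$, depending only on $n$ and $p$, such that $\|M_\varepsilon f\|_p\le K\|f\|_p$ for all polynomials $f$ and all signs $\varepsilon$.

**Proposition 8.** *Every $p\in(1,\infty)$ is admissible.*

*Proof.* The exponent $2$ is admissible by orthogonality. Each $M_\varepsilon$ acts as a self-adjoint operator on every finite cube $\{-1,1\}^A$, $A\subseteq\Gamma$. So the set of admissible exponents is closed under $p\mapsto p'$. By the Riesz–Thorin theorem it is an interval. It therefore suffices to show that if $p$ is admissible, so is $2p$.

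Let $p$ be admissible. Then $s=p'$ is admissible too. For each $J$,
$$|V_Jf|=\Big(\sum_u\Big|\sum_{t:\ t|_J=u}\Delta_tf\Big|^2\Big)^{1/2}.$$
Apply admissibility of $s$ to random signs $\varepsilon_t$ that depend only on $t|_J$, and use Khintchine's inequality. Summing over $J$, we obtain $N=N(n,p)\ge1$ such that
$$\|Wf\|_s\le N\|f\|_s\quad\text{for all polynomials }f.$$

Let $f$ be a function of mean zero on a finite cube $\{-1,1\}^A$. Let $w$ be a strictly positive function on that cube with $\|w\|_s=1$. Following Rubio de Francia's iteration [10], put
$$v=\sum_{i=0}^\infty(2N)^{-i}W^iw.$$
The series converges in the finite-dimensional space of functions on the cube. We have $v\ge w$ and $\|v\|_s\le2$. Since $W$ is sublinear and continuous, $Wv\le2Nv$. By Proposition 6, every closed $G$ satisfies
$$(E_Gv)\,E_G(v^{-1})\le2N\,(E_Gv)\,E_G\Big(\frac1{Wv}\Big)\le2NC_n.$$

Put $K=(2CNC_n)^{2(n+1)}$. By Lemma 7 and Hölder's inequality,
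$$\int|M_\varepsilon f|^2w\le\int|M_\varepsilon f|^2v\le K^2\int|f|^2v\le2K^2\|f\|_{2p}^2.$$
Taking the supremum over $w$ gives $\|M_\varepsilon f\|_{2p}\le\sqrt2K\|f\|_{2p}$. The constant does not depend on $A$. A general polynomial is handled by subtracting its mean. Hence $2p$ is admissible. $\blacksquare$

**Proof of Theorems A and B.** Let $1<p<\infty$. By Proposition 8, the identity $M_\varepsilon^2=I$ and Khintchine's inequality,
$$\|f\|_p\asymp_{n,p}\Big\|\Big(\sum_t|\Delta_tf|^2\Big)^{1/2}\Big\|_p$$
for all polynomials $f$. For fixed $t$, the functions $h_{t,\eta}$ lie in the range of $\Delta_t$ and have disjoint supports. Therefore, for all finitely supported coefficients,
$$\Big\|\sum_{h\in\mathcal H}a_hh\Big\|_p\asymp_{n,p}\Big\|\Big(\sum_{h\in\mathcal H}a_h^2h^2\Big)^{1/2}\Big\|_p.$$
The right side does not depend on the signs of the $a_h$. The span of $\mathcal H$ is dense, so $\mathcal H$ is an unconditional basis of $L_p(\{-1,1\}^{\omega_n})$.

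Now suppose $\operatorname{dens}L_p(\mu)\le\aleph_n$. By Maharam's theorem (see [6]), $L_p(\mu)$ is isometric to an $\ell_p$-sum of one-dimensional spaces and spaces $L_p(\{-1,1\}^{\kappa})$ with $\kappa$ infinite. Each $\kappa$ that occurs is one of $\omega_0,\dots,\omega_n$. The hypothesis of Theorem B for $n$ implies the hypothesis for every smaller index. So the summands have unconditional bases with a common constant, and the union of these bases is an unconditional basis of the sum.

For $n=1$ the only coherent map used is on $\omega_1$, and Lemma 1 provides it in ZFC. This proves Theorem A. $\blacksquare$

## 7. The role of the square hypothesis

Jensen showed that if $\square_\kappa$ fails, then $\kappa^+$ is a Mahlo cardinal in $L$ [4]. By Theorem B, a space $L_p(\mu)$ with $1<p<\infty$, of density less than $\aleph_\omega$ and without an unconditional basis, would therefore yield a Mahlo cardinal in $L$.

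Squares were used only to obtain coherent maps. Such a map on $\omega_2$ is incompatible with Chang's conjecture. To see this, suppose $\rho$ is one. Chang's conjecture gives a set $Z\subseteq\omega_2$ of order type $\omega_1$ and an ordinal $\delta<\omega_1$ such that $\rho(\beta,\alpha)\subseteq\delta$ for all $\beta\le\alpha$ in $Z$. Choose $\gamma<\omega_2$ above $Z$. By (ρ2), the finite sets $\rho(\alpha,\gamma)\setminus\delta$ increase with $\alpha\in Z$, so they stabilize at a finite set $F$. Then uncountably many $\alpha$ satisfy $\rho(\alpha,\gamma)\subseteq\delta\cup F$. Since $\delta\cup F$ has only countably many finite subsets, this contradicts (ρ3).

Whether ZFC alone gives an unconditional basis at density $\aleph_n$ for $n\ge2$ remains open.

## References

1. S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, *Some weighted norm inequalities concerning the Schrödinger operators*, Comment. Math. Helv. 60 (1985), 217–246.
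2. P. Enflo and H. P. Rosenthal, *Some results concerning $L^p(\mu)$-spaces*, J. Funct. Anal. 14 (1973), 325–348.
3. J. E. Hanson, *Uniqueness of constructible models in continuous logic*, arXiv:2501.02679.
4. R. B. Jensen, *The fine structure of the constructible hierarchy*, Ann. Math. Logic 4 (1972), 229–308.
5. W. B. Johnson and G. Schechtman, *Subspaces of $L_p$ that embed into $L_p(\mu)$ with $\mu$ finite*, Israel J. Math. 203 (2014), 211–222; arXiv:1301.4086.
6. H. E. Lacey, *The Isometric Theory of Classical Banach Spaces*, Springer, 1974.
7. L. Notaro, *Ladders and squares*, arXiv:2505.00414.
8. I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. 22 (1994), 1679–1706.
9. J. Rodríguez, *Open problems in Banach spaces and measure theory*, arXiv:1607.07787.
10. J. L. Rubio de Francia, *Factorization theory and $A_p$ weights*, Amer. J. Math. 106 (1984), 533–547.
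11. C. Thiele, S. Treil and A. Volberg, *Weighted martingale multipliers in the non-homogeneous setting and outer measure spaces*, Adv. Math. 285 (2015), 1155–1188; arXiv:1411.5345.
12. S. Todorcevic, *Walks on Ordinals and Their Characteristics*, Progress in Mathematics 263, Birkhäuser, 2007.
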